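\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vre}{\varepsilon}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\bv}{\mathbf{v}}

\title[Fourier coefficients of noncongruence cusp forms]{Fourier coefficients of noncongruence cusp forms via discrete lattice orbits in the plane}
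\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1939--40 Rankin and Selberg evaluated the mean square of the Fourier coefficients of a cusp form with an error $O(x^{3/5})$. In 1965 Selberg showed that their method applies to every subgroup of finite index in $\SL_2(\Z)$, and deduced the bound $c(n)=O(n^{k/2-1/5})$ for cusp forms of weight $k$ on noncongruence subgroups. We improve both exponents. For holomorphic and Maass cusp forms with an arbitrary unitary representation of $\SL_2(\Z)$ we prove the error estimate $O(x^{3/5-1/310+\vre})$. For noncongruence subgroups this gives
$$
c(n)=O\left(n^{\frac k2-\frac15-\frac1{620}+\vre}\right).
$$
For two distinct Hecke eigenforms of level one we obtain
$$
\sum_{n\le x}\lambda_f(n)\lambda_{f^*}(n)=O\left(x^{\frac35-\frac1{310}+\vre}\right).
$$
The proof expresses an oscillating sum of Rankin--Selberg coefficients as a sum of operators indexed by a discrete lattice orbit in the plane, and extracts cancellation from their commutators.
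\end{abstract}

\maketitle

\section{Introduction}

A problem going back to Ramanujan asks for the size of the Fourier coefficients of a cusp form. Let $\Gamma'$ be a subgroup of finite index in $\SL_2(\Z)$, and let
$$
\varphi(z)=\sum_{n\ge1}c(n)e^{2\pi i nz/N}
$$
be a holomorphic cusp form of weight $k$ for $\Gamma'$. Hecke's estimate $c(n)=O(n^{k/2})$ follows at once from the boundedness of $y^{k/2}|\varphi(x+iy)|$. If $\Gamma'$ is a congruence subgroup, the optimal bound $O(n^{(k-1)/2+\vre})$ is known, by work of Deligne \cite{De} (and of Deligne and Serre for $k=1$). However, most subgroups of finite index are not congruence subgroups, and for them Hecke operators give no information. Sarnak has suggested that the Ramanujan bound may hold even for non-arithmetic lattices (see \cite[\S0.7]{BR99}), but what has been proved is much weaker. It comes from the mean square of the coefficients, and we begin by summarizing the relevant results of \cite{Ra,Se40,Se65}.

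\begin{theorem}[Rankin 1939; Selberg 1940, 1965]\label{thm:RS}
\hfill
\begin{itemize}
\item[(a)] If $\Gamma'=\SL_2(\Z)$, then $\sum_{n\le x}|c(n)|^2n^{1-k}=c_\varphi x+O(x^{3/5})$.
\item[(b)] The same estimate holds for vector valued cusp forms transforming under a unitary representation of $\SL_2(\Z)$.
\item[(c)] For every $\Gamma'$ of finite index, $c(n)=O(n^{k/2-1/5})$.
\end{itemize}
\end{theorem}

Lowering the exponent $3/5$ is known as the \emph{Rankin--Selberg problem}. For a single Hecke eigenform of level one it was solved by Huang \cite{Hu}, and Dasgupta, Leung and Young \cite{DLY} later reached $4/7+\vre$. These works use the factorization of the Rankin--Selberg $L$-function into the Riemann zeta function and the symmetric square $L$-function. No such factorization is available for a noncongruence form, or even for the convolution of two distinct eigenforms. As far as we know, neither (b) nor (c) has been improved by a power. For arbitrary non-uniform lattices, Good \cite{Go} proved the weaker bound $O(n^{k/2-1/6})$, and Bernstein and Reznikov \cite{BR99} proved its analogue for Maass forms; see \cite{Re,FFT} for other approaches.

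In this paper we lower the exponent in (b) from $\frac35$ to $\frac{37}{62}+\vre=\frac35-\frac1{310}+\vre$. Consequently, for every subgroup of finite index,
\begin{equation}\label{eq:intro}
c(n)=O\left(n^{\frac k2-\frac15-\frac1{620}+\vre}\right).
\end{equation}
Thus Selberg's exponent is not the true one. The gain is small, and the Ramanujan bound for noncongruence subgroups remains open.

Our argument has features in common with the method used by Burrin, Nevo, R\"uhr and Weiss \cite{BNRW} to count points of a discrete lattice orbit in the plane. They smooth the counting function, shift a contour in an integral of Eisenstein series, and estimate the result on dyadic ranges. To treat regions other than discs they use $\Theta$-transforms, that is, sums over the orbit in which the weight of a point depends on its direction as well as its length. Both devices have counterparts here, and we adopt their language of $\Theta$-transforms. The contour shift reduces our problem to finding cancellation in a certain oscillating sum. We then write this sum as a $\Theta$-transform in which the weight of an orbit point is an \emph{operator}, namely a small shear in the direction of that point. Two such shears commute up to a rapidly oscillating scalar, and this is the source of the cancellation.

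In \S\ref{sec:results} we state our results and compare them with earlier work. In \S\ref{sec:tools} we list the standard facts we need, construct a test vector, and prove some estimates for discrete orbits. In \S\ref{sec:contour} we perform the contour shift, which reduces everything to Theorem \ref{thm:twist}. That theorem is proved in \S\ref{sec:twist}, which contains the main new argument. A fourth moment bound is proved in the appendix.

\section{Definitions and results}\label{sec:results}

\subsection{Cusp forms and their mean square}
Let $G=\SL_2(\R)$, $e(x)=e^{2\pi ix}$, and
$$
u_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad
\bar u_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.
$$
Define $\sU,\sH,\sV$ in the Lie algebra by $u_x=\exp(x\sU)$, $a_{e^t}=\exp(t\sH)$ and $\bar u_r=\exp(r\sV)$. Let $\Gamma\subset G$ be a non-uniform lattice, conjugated so that $u_x\in\Gamma$ exactly when $x\in\Z$, and put $N_0=\{u_x:x\in\Z\}$ and $\XX=\Gamma\backslash G$. Let $\rho$ be a unitary representation of $\Gamma$ on a finite dimensional Hilbert space $\mathcal H$. Inner products are linear in the first variable.

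\begin{definition}
A \emph{cusp form for $(\Gamma,\rho)$} is a nonzero function $f:\Hyp\to\mathcal H$ such that $f(\gamma z)=(cz+d)^k\rho(\gamma)f(z)$ for every $\gamma\in\Gamma$ with bottom row $(c,d)$, the function $y^{k/2}|f(x+iy)|$ decays exponentially in every cusp, and one of the following holds:
\begin{itemize}
\item $k$ is a positive integer and $f$ is holomorphic;
\item $k=0$ and $f$ is a Laplace eigenfunction with eigenvalue $\frac14-\nu^2>0$ (a \emph{Maass form}).
\end{itemize}
\end{definition}

We define the normalized coefficients $A_f(n)\in\mathcal H$ by
\begin{equation}\label{eq:fourier}
y^{k/2}f(x+iy)=\sum_{n\ne0}\frac{A_f(n)}{|n|^{1/2}}\,W_f(ny)\,e(nx).
\end{equation}
In the holomorphic case $W_f(t)=t^{k/2}e^{-2\pi t}$ for $t>0$, and $W_f$ and $A_f$ vanish at negative arguments. In the Maass case $W_f(t)=|t|^{1/2}K_\nu(2\pi|t|)$.

\medskip
\emph{Warning:} The frequencies $n$ in \eqref{eq:fourier} need not be integers. They are the real numbers for which $e(n)$ is an eigenvalue of $\rho(u_1)$, and $A_f(n)$ lies in the corresponding eigenspace. These eigenspaces are orthogonal, so Parseval's identity on $[0,1]$ keeps its usual form.
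\medskip

Throughout, implicit constants may depend on the group, on the cusp forms, on fixed smooth weights, and on an arbitrarily small $\vre>0$, whose value may change from line to line. Our main result is:

\begin{theorem}\label{thm:main}
Let $\Gamma=\SL_2(\Z)$, let $\rho$ be any finite dimensional unitary representation, and let $f$ be a cusp form for $(\Gamma,\rho)$. Then there is $c_f>0$ such that
$$
\sum_{|n|\le x}|A_f(n)|^2=c_fx+O\left(x^{\frac{37}{62}+\vre}\right).
$$
\end{theorem}

\begin{corollary}\label{cor:noncong}
Let $\varphi$ be a scalar valued holomorphic or Maass cusp form for a subgroup $\Gamma'$ of finite index in $\SL_2(\Z)$. Then its coefficients, normalized as in \eqref{eq:fourier}, satisfy
$$
A_\varphi(n)=O\left(|n|^{\frac{3}{10}-\frac1{620}+\vre}\right).
$$
In particular \eqref{eq:intro} holds.
\end{corollary}

\begin{proof}
The translates $\varphi|_k\gamma$, for $\gamma\in\Gamma'\backslash\SL_2(\Z)$, are the components of a cusp form $f$ for a permutation representation of $\SL_2(\Z)$. The jump at $|n|$ of the sum in Theorem \ref{thm:main} is at least $|A_\varphi(n)|^2$, and $\frac{37}{124}=\frac3{10}-\frac1{620}$.
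\end{proof}

The method also gives information for the modular group itself. In the following setting the classical exponent is again $3/5$; for holomorphic forms a power of $\log x$ was saved by L\"u \cite{Lu}.

\begin{theorem}\label{thm:pairs}
Let $f,f^*$ be non-proportional cuspidal Hecke eigenforms for $\SL_2(\Z)$, each holomorphic or Maass, with normalized Hecke eigenvalues $\lambda_f(n),\lambda_{f^*}(n)$. Then
$$
\sum_{n\le x}\lambda_f(n)\lambda_{f^*}(n)=O\left(x^{\frac{37}{62}+\vre}\right).
$$
\end{theorem}

\subsection{Oscillating sums}
Both theorems follow from the next estimate, in which $\Gamma$ need not be arithmetic.

\begin{theorem}\label{thm:twist}
Let $\Gamma$ be any non-uniform lattice, let $f,f^*$ be cusp forms for $(\Gamma,\rho)$, and let $w$ be a real smooth function supported in $[1,4]$. For $X,T\ge1$ put
$$
S(X,T)=\sum_{n>0}\langle A_f(n),A_{f^*}(n)\rangle\, w\left(\frac nX\right)e\left(T\Big(\frac nX\Big)^{1/4}\right).
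$$
Then
\begin{equation}\label{eq:twist}
S(X,T)\ll X^{1+\vre}\left(\Big(\frac{T^4}{X^3}\Big)^{\frac1{28}}+\Big(\frac X{T^6}\Big)^{\frac1{224}}\right).
\end{equation}
\end{theorem}

The trivial bound is $O(X)$, so \eqref{eq:twist} saves a power for $X^{1/6+\vre}<T<X^{3/4-\vre}$. Interchanging $f$ and $f^*$ and conjugating gives the same bound with the opposite sign in the phase. Replacing two Maass forms by their complex conjugates gives it for the sum over $n<0$, with $|n|$ in place of $n$ in the weight and the phase.

\subsection{Relation to earlier work}
Sums like $S(X,T)$, for scalar forms on $\SL_2(\Z)$ and more general phases, were estimated by Huang, Sun and Zhang \cite{HSZ} using the delta method. Their bound $T^{2/5}X^{3/4+\vre}$ is nontrivial only when $T<X^{5/8}$. The Rankin--Selberg problem requires cancellation for $T$ near $X^{2/3}$, which lies beyond that range.

Several of our ingredients have precedents. The reduction of the Rankin--Selberg problem to an oscillating sum is classical, and is also the first step in \cite{Hu}. Estimating Fourier coefficients by choosing a suitable vector in the automorphic representation is the approach of \cite{BR99,Re}. Our vector is a twisted horocycle average, as in \cite{Ve,FFT}, and is microlocalized in the sense of Nelson and Venkatesh \cite{NV}. Its fourth moment bound is akin to the bound for $K$-types of Bernstein and Reznikov \cite{BR10}, and our proof imitates the classical $L^4$ argument of restriction theory \cite{Zy}. The principle that irregular commutation relations force a sum of unitary operators to have small norm is familiar in quantum information theory, see e.g.\ \cite{HO}. What appears to be new is its use for the shears attached to a discrete orbit.

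\section{Some tools}\label{sec:tools}

\subsection{Kirillov functions and Eisenstein series}
We identify a cusp form $f$ with the function $g\mapsto(ci+d)^{-k}f(gi)$ on $G$, where $(c,d)$ is the bottom row of $g$. It satisfies $f(\gamma g)=\rho(\gamma)f(g)$, and it is bounded together with all its derivatives under the right translation action $\pi$. It generates an irreducible unitary representation, whose space of smooth vectors we denote by $V_f$. Since $\rho$ is unitary, $|F|$ is a function on $\XX$ for each $F\in V_f$, and we write $\|F\|_p$ for its $L^p$ norm. Haar measure is normalized so that $dg=y^{-2}\,dx\,dy\,dr$ for $g=u_xa_y\bar u_r$. For a function $W$ on $\R^\times$ we put $\|W\|^2=\int|W(t)|^2\,dt/|t|$.

The following list contains the standard facts about cusp forms that we will use.

\begin{theorem}\label{thm:facts}
Let $f$ be a cusp form for $(\Gamma,\rho)$.
\begin{itemize}
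\item[{\bf (MS)}] For all $x>0$, $\sum_{|n|\le x}|A_f(n)|^2\ll x$.
\item[{\bf (K1)}] There is a linear map $F\mapsto W_F$ from $V_f$ to $C^\infty(\R^\times)$, taking $f$ to $W_f$, such that
$$
F(u_xa_y)=\sum_{n\neq0}\frac{A_f(n)}{|n|^{1/2}}\,W_F(ny)\,e(nx).
$$
\item[{\bf (K2)}] There is $C_f>0$ such that $\|F\|_2=C_f\|W_F\|$ for all $F\in V_f$.
\item[{\bf (K3)}] The operator $\pi(u_xa_y)$ takes $W_F(t)$ to $e(tx)W_F(ty)$. For some real $\lambda=\lambda(f)$, the elements $\sU,\sH,\sV$ act on $W_F$ respectively by
$$
2\pi it,\qquad t\frac d{dt},\qquad \frac i{2\pi}\Big(t\frac{d^2}{dt^2}+\frac\lambda t\Big).
$$
\item[{\bf (FE)}] Let $\Gamma=\SL_2(\Z)$. Let $b(n)=|A_f(n)|^2$, or, in the setting of Theorem \ref{thm:pairs}, let $b(n)=\lambda_f(n)\lambda_{f^*}(n)$ for $n\geq1$ and $b(n)=0$ otherwise. Then
$$
\mathcal Z(s)=\zeta(2s)\sum_{n\ne0}b(n)|n|^{-s}
$$
continues meromorphically to the plane, with polynomial growth in vertical strips. In the first case its only pole is a simple pole at $s=1$, and in the second case it is entire. Moreover
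$$
\mathcal Z(s)=\gamma(s)\mathcal Z(1-s),\qquad
\gamma(s)=\pm\pi^{4s-2}\prod_{j=1}^4\frac{\mathbf\Gamma\big(\frac{1-s+\alpha_j}2\big)}{\mathbf\Gamma\big(\frac{s+\alpha_j}2\big)},
$$
where $\mathbf\Gamma$ is Euler's function and $\re\alpha_j>-1$.
\end{itemize}
\end{theorem}

\begin{proof}
Since $f$ is bounded on $G$, Parseval's identity gives $\sum|A_f(n)|^2|n|^{-1}|W_f(ny)|^2\ll1$ for all $y>0$. Letting $y$ run over a geometric progression gives {\bf (MS)}.

Items {\bf (K1)}--{\bf (K3)} describe the Kirillov model, see \cite[\S5]{JL} and \cite{CPS}. The formula for $\sV$ expresses the fact that the Casimir element $\sH^2-\sH+\sU\sV$ acts by a real scalar $-\lambda$.

For the first case of {\bf (FE)} we follow \cite{Se65}. The function $y^k|f(x+iy)|^2$ is $\SL_2(\Z)$-invariant. Integrate it against the completed Eisenstein series $\pi^{-s}\mathbf\Gamma(s)\zeta(2s)E(z,s)$, which is invariant under $s\mapsto1-s$ and has only simple poles at $0$ and $1$. Unfolding gives a constant multiple of $\pi^{-2s}\prod_j\mathbf\Gamma(\frac{s+\alpha_j}2)\mathcal Z(s)$, where $(\alpha_j)$ is $(0,1,k-1,k)$ or $(0,0,2\nu,-2\nu)$. This integral is bounded in vertical strips away from its poles, so the Phragm\'en--Lindel\"of principle gives the growth of $\mathcal Z$. In the second case $\mathcal Z(s)=L(s,f\times f^*)$, see \cite{Ja} and \cite[\S\S5.11--5.12]{IK}.
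\end{proof}

\subsection{A test vector}
Fix a real even $\varpi\in C_c^\infty(-1,1)$ with $\int\varpi^2=1$. We need a vector on which small elements of $G$ act almost by scalars.

\begin{proposition}\label{prop:vector}
For all large $L$ there is $F\in V_f$ with $W_F(t)=L^{1/2}\varpi(t/L-L)$. Writing $W_r=W_{\pi(\bar u_r)F}$, we have, uniformly for $|r|\le1$:
\begin{itemize}
\item[(a)] $\|F\|_2\ll1$, and $F^\sharp=|(\sU-2\pi iL^2)F|+|\sH F|+|\sV F|$ satisfies $\|F^\sharp\|_2\ll L$.
\item[(b)] $\|W_r\|\ll1$ and $\|(tL^{-2}-1)W_r\|\ll L^{-1}$.
\item[(c)] If $F^*$ and $W_r^*$ are constructed in the same way from a second cusp form $f^*$, then $\int W_r\overline{W_r^*}\,dt/|t|=1+O(L^{-1})$.
\item[(d)] $\|F\|_4^4\ll\log L$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $y_0>0$ with $W_f(y_0)\ne0$. By {\bf (K3)} there is a Schwartz function $h$ such that $f_0=\int h(x)\pi(u_xa_{y_0})f\,dx$ has $W_{f_0}=1$ near $t=1$. Since $\Ad(u_x)$ is polynomial in $x$, the function $f_0$ and all its derivatives are bounded. Set
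\begin{equation}\label{eq:defF}
F=\pi(a_{L^{-2}})\Big(L^{1/2}\int_\R\widehat\varpi(\xi)\,e(-L\xi)\,\pi(u_{L\xi})f_0\,d\xi\Big).
\end{equation}
By Fourier inversion $W_F$ is as stated. It is supported in $|t-L^2|\le L$, and (a) follows from {\bf (K2)} and {\bf (K3)}.

We have $\Ad(\bar u_{-r})\sU=\sU+2r\sH-r^2\sV$ and $\Ad(\bar u_{-r})\sH=\sH-r\sV$. Hence (a) also holds for $\pi(\bar u_r)F$. This gives (b), and also $\|t\,\partial_tW_r\|\ll L$.

For (c), fix $\chi_0\in C_c^\infty(0,\infty)$ equal to $1$ near $1$, and let $Q(r)=\int\chi_0(tL^{-2})W_r\overline{W_r^*}\,dt/t$. By (b), $Q(r)$ differs from the integral in (c) by $O(L^{-2})$, and clearly $Q(0)=1+O(L^{-1})$. Since $\partial_rW_r=\sV W_r$,
$$
Q'(r)=\frac i{2\pi}\int_0^\infty\chi_0\Big(\frac t{L^2}\Big)\left[\partial_t\big(\overline{W_r^*}\,\partial_tW_r-W_r\,\partial_t\overline{W_r^*}\big)+\frac{\lambda(f)-\lambda(f^*)}{t^2}W_r\overline{W_r^*}\right]dt.
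$$
Integrating the first term by parts and using Cauchy--Schwarz, we get $Q'(r)\ll L^{-2}\cdot L+L^{-2}$, which proves (c). Part (d) is proved in the appendix.
\end{proof}

Let $Z=(Z_{ij})$ be an element of the Lie algebra. Differentiating $e(-tL^2Z_{12})F(g\exp tZ)$ with respect to $t$ gives
\begin{equation}\label{eq:scalar}
\big|F(g\exp Z)-e(L^2Z_{12})F(g)\big|\ll\|Z\|\int_0^1F^\sharp(g\exp tZ)\,dt .
\end{equation}

\subsection{Discrete orbits in the plane}\label{subsec:orbits}
We let $G$ act on row vectors from the right. Let $\mathbf e=(0,1)$, whose stabilizer in $\Gamma$ is $N_0$. For a parameter $R\ge1$ we consider the rescaled discrete orbit and its translates,
$$
Y=R^{-1}\mathbf e\,\Gamma,\qquad Y_g=Yg\quad(g\in\XX).
$$
For $v=(c,d)$ with $d>0$ we call $r=c/d$ the \emph{slope} of $v$. Primes, tildes and subscripts on $v$ are inherited by $c,d,r$. For $j=1,2,3$ define the convex sets
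$$
B_j=\{(c,d):\ 1/j\le d\le2j,\ |c|\le jd\}.
$$
By Shimizu's lemma \cite{Sh}, two vectors of $\mathbf e\,\Gamma$ either agree up to sign or have determinant at least $1$ in absolute value (for $\SL_2(\Z)$ this is obvious). Since $\det(v,v')=dd'(r-r')$, it follows that, uniformly in $g$,
\begin{equation}\label{eq:sep}
|r-r'|\gg R^{-2}\ \text{ for distinct }v,v'\in Y_g\cap B_3,\qquad |Y_g\cap B_3|\ll R^2 .
\end{equation}

An expression $\int_\XX\sum_{v,v'\in Y_g}(\cdots)\,dg$ is an integral over the space
$$
\mathcal P=\Gamma\backslash(Y\times Y\times G),\qquad\text{where }\ \gamma(m,m',g)=(m\gamma^{-1},m'\gamma^{-1},\gamma g),
$$
with $v=mg$ and $v'=m'g$. We will change variables on this space.

\begin{lemma}\label{lem:perturb}
Let $q:B_2\times B_2\to G$ be smooth, and suppose that $q-1$ and its first derivatives are $O(\delta)$, where $\delta$ is sufficiently small. Then for every measurable $\Phi\ge0$ on $\XX$,
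$$
\int_\XX\sum_{v,v'\in Y_h\cap B_2}\Phi\big(h\,q(v,v')\big)\,dh\ll R^4\int_\XX\Phi .
$$
\end{lemma}

\begin{proof}
Fix $m,m'\in Y$. On the set of $h\in G$ with $mh,m'h\in B_2$, write $q_h=q(mh,m'h)$ and consider the map $h\mapsto hq_h$. In a left invariant frame its differential is $1+O(\delta)$. It is also injective. Indeed, if $hq_h=h_1q_{h_1}$, then
$$
\|h^{-1}h_1-1\|\ll\|q_h-q_{h_1}\|\ll\delta\|h^{-1}h_1-1\|,
$$
so $h=h_1$. These maps are $\Gamma$-equivariant, so they define an injective map from a subset of $\mathcal P$ to $\mathcal P$, with Jacobian $1+O(\delta)$. Its image lies in the set where both vectors belong to $B_3$. Now apply \eqref{eq:sep}.
\end{proof}

We also need to count quadruples. Define a measure $\MM$ on quadruples $\bv=(v_1,\dots,v_4)$ of nonzero vectors by
$$
\int\mathcal K\,d\MM=\int_\XX\sum_{\bv\in Y_h^4}\mathcal K(\bv)\,dh .
$$
It is invariant under the diagonal action of $G$, and $\MM(B_3^4)\ll R^8$. Through this action we regard $\sU$ and $\sH$ as vector fields. Put
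\begin{gather*}
\omega(v,v')=\frac{\det(v,v')}{\sqrt{dd'}}=\sqrt{dd'}\,(r-r'),\\
D(\bv)=\omega(v_1,v_2)-\omega(v_3,v_2)+\omega(v_3,v_4)-\omega(v_1,v_4).
\end{gather*}
Since the determinant is invariant, $va_y=(cy^{1/2},dy^{-1/2})$ and $vu_x=(c,d+cx)$, we have
\begin{equation}\label{eq:omega}
\sH\omega=\tfrac12\,\omega,\qquad \sU\omega=-\tfrac12(r+r')\,\omega .
\end{equation}

\begin{proposition}\label{prop:quadruples}
For every $\eta>0$,
$$
\MM\big(\{\bv\in B_2^4:\ |\sH D|+|\sU D|\le\eta\}\big)\ll R^8\big(R^{-2}+\eta^{1/2}\big)\log^2(2R).
$$
\end{proposition}

\begin{proof}
Write $z_j=\sqrt{d_j}$. By \eqref{eq:omega} we have $\sH D=D/2$ and
\begin{gather*}
-2\,\sU D-(r_2+r_4)D=(z_2-z_4)\,\Pi,\\
\text{where }\ \Pi=z_1(r_1-r_2)(r_1-r_4)-z_3(r_3-r_2)(r_3-r_4).
\end{gather*}
So on our set, either $d_2-d_4\ll\eta^{1/2}$ or $\Pi\ll\eta^{1/2}$. It suffices to show that for $R^{-2}\le\tau\le1$, each of the conditions $|d_2-d_4|\le\tau$ and $|\Pi|\le\tau$ defines a subset of $B_2^4$ of measure $O(R^8\tau\log^2(2R))$. We will use the following consequence of \eqref{eq:sep}:
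\begin{equation}\label{eq:harmonic}
\sum_{\substack{v,v'\in Y_h\cap B_3\\ v\ne v'}}\frac1{|r-r'|}\ll R^4\log(2R).
\end{equation}

For the first condition, replace $h$ by $hu_x$ and average over $x$ in a small fixed interval around $0$. For distinct $v_2,v_4\in Y_h\cap B_3$, the set of such $x$ with $|d_2-d_4+x(c_2-c_4)|\le\tau$ has measure $\ll\tau/\|v_2-v_4\|\ll\tau/|r_2-r_4|$. By \eqref{eq:harmonic}, the average number of pairs $(v_2,v_4)$ is $O(R^2+R^4\tau\log(2R))$. There are $O(R^4)$ pairs $(v_1,v_3)$, so this is enough.

We treat the second condition for each $h$ separately. Let $\alpha r+\beta$ be an affine function with $0<\sigma=|\alpha|+|\beta|\ll1$. By \eqref{eq:sep}, for any $t>0$ at most $O(1+R^2t/\sigma)$ points of $Y_h\cap B_2$ satisfy $|\alpha r+\beta|\le t$. Taking $t=\tau,2\tau,4\tau,\dots$ gives
\begin{equation}\label{eq:affine}
\sum_{v\in Y_h\cap B_2}\min\Big(1,\frac\tau{|\alpha r+\beta|}\Big)\ll1+\frac{R^2\tau}\sigma\log(2R).
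\end{equation}
There are $O(R^6)$ quadruples with $v_1=v_3$, so fix $v_1\neq v_3$, and let
$$
\ell(r)=z_1(r_1-r)-z_3(r_3-r).
$$
Since $\ell(r_3)=z_1(r_1-r_3)$, this affine function has $\sigma\gg|r_1-r_3|$. For fixed $v_2$, the quantity $\Pi$ is an affine function of $r_4$ with leading coefficient $-\ell(r_2)$. So there are $O(1+R^2\min(1,\tau/|\ell(r_2)|))$ choices of $v_4$. By \eqref{eq:affine}, the number of pairs $(v_2,v_4)$ is
$$
\ll R^2+\frac{R^4\tau\log(2R)}{|r_1-r_3|}.
$$
Summing over $v_1\ne v_3$ by means of \eqref{eq:harmonic} completes the proof.
\end{proof}

\section{The error term $O\big(x^{\frac{37}{62}+\vre}\big)$}\label{sec:contour}

In this section we assume Theorem \ref{thm:twist} and deduce the other two theorems. As in \cite[\S4]{BNRW}, we smooth the counting function at a relative scale $1/U$, shift a contour, and balance the two errors. Since the Eisenstein series is that of the modular group, we can move past the critical line. This produces a dual sum of length $U^4/x$. The trivial bound for the dual sum gives the total error $x/U+U^{3/2}$, and hence the exponent $3/5$. Theorem \ref{thm:twist} allows us to take $U$ a little larger than $x^{2/5}$.

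\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:pairs}]
Let $b(n)$ and $\mathcal Z(s)$ be as in {\bf (FE)}, and let $c_0$ be the residue of $\mathcal Z$ at $1$. Write
$$
\mathcal Z(s)=\sum_{l}B(l)\,l^{-s},\qquad B(l)=\sum_{j^2|n|=l}b(n),\qquad \NN(x)=\sum_{l\le x}B(l),
$$
where $j$ runs over the positive integers. By {\bf (MS)}, $\sum_{l\le y}|B(l)|\ll y$ for all $y>0$. Fix a smooth $\beta\ge0$ supported in $[0,1]$ with integral $1$, and let $\tilde\beta(s)=\int\beta(u)e^{us}du$. For large $x$ put
$$
U=x^{\frac{25}{62}},\qquad \NN_U(x)=\int\beta(u)\,\NN(xe^{u/U})\,du .
$$

\medskip
\emph{Step 1. Shifting the contour.} By Mellin inversion,
$$
\NN_U(x)=\frac1{2\pi i}\int_{\re s=2}\mathcal Z(s)\,\tilde\beta(s/U)\,x^s\,\frac{ds}s .
$$
Since $\tilde\beta$ decays rapidly in vertical strips, we may move the contour to $\re s=-1$ and apply the functional equation. The poles at $1$ and $0$ contribute $c_0x+O(x/U)$. Thus
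\begin{equation}\label{eq:dual}
\NN_U(x)=c_0x+O\Big(\frac xU\Big)+\sum_l\frac{B(l)}l\,\mathcal J(xl),
\end{equation}
where
$$
\mathcal J(y)=\frac1{2\pi i}\int_{\re s=-\sigma}\gamma(s)\,\tilde\beta(s/U)\,y^s\,\frac{ds}s .
$$
Here any $\sigma>0$ may be used, because $\gamma$ has no poles in $\re s<0$.

\medskip
\emph{Step 2. The kernel.} Stirling's formula gives $\gamma(-\sigma+it)\ll(1+|t|)^{2+4\sigma}$, so
\begin{equation}\label{eq:tail}
\mathcal J(y)\ll_\sigma U^2(U^4/y)^\sigma .
\end{equation}
We also claim that for $y\ge1$ and certain constants $c_\pm$,
\begin{equation}\label{eq:kernel}
\mathcal J(y)=\sum_\pm c_\pm\int\beta(u)\,y_u^{3/8}\,e\big(\pm4y_u^{1/4}\big)\,du+O\big(y^{1/8}\big),\qquad y_u=ye^{u/U}.
\end{equation}
To see this, take $s=-1+it$. Bounded $t$ contribute $O(1)$. For large $t>0$, Stirling's formula gives
$$
\gamma(s)/s=t^5m(t)\,e^{-4it\log(t/2\pi e)},\qquad m(t)=m_0+O(t^{-1}),\quad m^{(j)}(t)\ll t^{-j}.
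$$
Use a smooth dyadic partition in $t$, and on each block insert the definition of $\tilde\beta$. The phase is $t\log y_u-4t\log(t/2\pi e)$. Its derivative is $4\log(t_0/t)$, where $t_0=2\pi y_u^{1/4}$, and its value at $t_0$ is $8\pi y_u^{1/4}$. By repeated integration by parts, the blocks disjoint from $[t_0/2,2t_0]$ contribute $O(1)$ in total. On the remaining blocks, stationary phase gives a constant multiple of $y_u^{-1}t_0^{11/2}e(4y_u^{1/4})$, with an error $O(y^{-1}t_0^{9/2})$. Negative $t$ are treated in the same way, and \eqref{eq:kernel} follows.

\medskip
\emph{Step 3. The dual sum.} Put $X_0=U^4/x=x^{19/31}$. In \eqref{eq:dual} write $l=j^2|n|$, and decompose the sum over $n$ smoothly into ranges $X\le|n|\le4X$, where $X\gg1$ runs over powers of $2$. By \eqref{eq:tail} with $\sigma$ large, the pairs $(j,X)$ with $j^2X>X_0x^\vre$ contribute $O(1)$. For the other pairs we insert \eqref{eq:kernel}, whose error term contributes $O(x^\vre(xX_0)^{1/8})=O(x^\vre U^{1/2})$.

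What remains, for each $j$, $X$ and $u$, is $O(x^{3/8}j^{-5/4}X^{-5/8})$ times a bounded number of sums of the type $S(X,T)$, with a fixed weight $w$ and
$$
T=4\big(xe^{u/U}j^2X\big)^{1/4}.
$$
We apply Theorem \ref{thm:twist} and the comments following it (for bounded $X$ the estimate is trivial). The contribution of $(j,X)$ is
$$
\ll x^\vre j^{-\frac54+\frac1{14}}\left(x^{\frac{23}{56}}X^{\frac{17}{56}}+x^{\frac{165}{448}}X^{\frac{167}{448}}\right).
$$
The sum over $j$ converges. Both terms in parentheses increase with $X$, and both equal $x^{37/62}$ at $X=X_0$. Since also $x/U=x^{37/62}$, we obtain
\begin{equation}\label{eq:smooth}
\NN_U(x)=c_0x+O\big(x^{\frac{37}{62}+\vre}\big).
\end{equation}

\medskip
\emph{Step 4. Removing the smoothing.} If $b(n)=|A_f(n)|^2$, then $\NN$ is non-decreasing, so $\NN_U(xe^{-1/U})\le\NN(x)\le\NN_U(x)$. Hence
\begin{equation}\label{eq:sharp}
\NN(x)=c_0x+O\big(x^{\frac{37}{62}+\vre}\big).
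\end{equation}
In the setting of Theorem \ref{thm:pairs} we have $2|b(n)|\le\lambda_f(n)^2+\lambda_{f^*}(n)^2$. Applying \eqref{eq:sharp} to $f$ and to $f^*$ gives
$$
|\NN(x)-\NN_U(x)|\le\sum_{x<l\le xe^{1/U}}|B(l)|\ll x^{\frac{37}{62}+\vre},
$$
so by \eqref{eq:smooth} the estimate \eqref{eq:sharp} holds in this case too, with $c_0=0$.

Finally, \eqref{eq:sharp} is valid for all $x>0$, since $\NN$ vanishes near $0$. By M\"obius inversion, and because $\frac{37}{62}>\frac12$,
$$
\sum_{|n|\le x}b(n)=\sum_{j\ge1}\mu(j)\,\NN(x/j^2)=\frac{c_0}{\zeta(2)}\,x+O\big(x^{\frac{37}{62}+\vre}\big).
$$
This proves both theorems.
\end{proof}

\section{Cancellation in oscillating sums}\label{sec:twist}

We first describe the idea in a model case. Suppose that unitary operators $\mathcal W_1,\dots,\mathcal W_M$ satisfy $\mathcal W_j^*\mathcal W_i=\Omega_{ij}\mathcal W_i\mathcal W_j^*$ for some scalars $\Omega_{ij}$. Then for a unit vector $F$,
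$$
\Big\|\sum_i\mathcal W_iF\Big\|^2=\sum_{i,j}\Omega_{ij}\langle\mathcal W_j^*F,\mathcal W_i^*F\rangle\le M\|\Omega\|,
$$
where $\|\Omega\|$ is the operator norm of the matrix $(\Omega_{ij})$. Any saving over the trivial bound $\|\Omega\|\le M$ therefore gives cancellation, without further information about $F$. In our situation the operators are indexed by about $R^2$ points of a discrete orbit, and they move points of $G$ by a small distance $\delta$. Their commutators move points by $O(\delta^2)$, and by \eqref{eq:scalar} such motions act on the test vector almost as scalars. These scalars depend on the point of $\XX$, and we bound the norm of the resulting matrix on average.

\begin{proof}[Proof of Theorem \ref{thm:twist}]
By {\bf (MS)} we may assume that $X$ is large and that $X^{1/6}\le T\le X^{3/4}$. Set
$$
R=X^{\frac37}T^{-\frac47}\ge1,\qquad L=\frac{X^{1/2}}R=X^{\frac1{14}}T^{\frac47},\qquad \delta=\frac T{L^2}=(XT)^{-\frac17}.
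$$
Then $L$ is large, $\delta$ is small, and
\begin{equation}\label{eq:params}
\delta^2L=R^{-1/2},\qquad T\delta=(T^6/X)^{1/7}\ge1,\qquad L^{-1}\le\delta\le(T\delta)^{-1/2}.
\end{equation}
We use the notation of \S\ref{subsec:orbits} with this $R$, and the vectors $F,F^*$ of Proposition \ref{prop:vector} with this $L$.

Fix a real smooth $\chi$ supported in $[-1,1]$ with integral $1$. For $v=(c,d)$ with $d>0$ define
\begin{gather*}
\psi(v)=\chi(c/d)\,w(d^2),\qquad \theta(v)=\tfrac34T\sqrt d,\\
P(v)=\frac1{4d^{3/2}}\begin{pmatrix}cd&d^2\\-c^2&-cd\end{pmatrix},\qquad p(v)=\exp(\delta P(v))=1+\delta P(v).
\end{gather*}
For $d\le0$ put $\psi(v)=\theta(v)=0$ and $p(v)=1$. The function $\psi$ is supported in $B_1$, and for $d>0$,
\begin{equation}\label{eq:shear}
v'P(v)=\tfrac14d^{-3/2}\det(v',v)\,v .
\end{equation}
In particular $v\,p(v)=v$. Our operator valued $\Theta$-transform is
$$
\Theta F(g)=\sum_{v\in Y_g}\psi(v)\,e(\theta(v))\,F\big(g\,p(v)\big).
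$$

\medskip
\emph{Step 1. Unfolding.} Let $I=\int_\XX\langle\Theta F,F^*\rangle\,dg$. We claim that
\begin{equation}\label{eq:unfold}
S(X,T)=L^2I+O(X\delta).
\end{equation}
Since $\rho$ is unitary,
$$
I=\int_{N_0\backslash G}\psi(v)\,e(\theta(v))\,\big\langle F(g\,p(v)),F^*(g)\big\rangle\,dg,\qquad v=R^{-1}\mathbf eg .
$$
On the support of $\psi$ we can write $g=u_xa_y\bar u_r$, and then $v=R^{-1}y^{-1/2}(r,1)$. Put $\phi(n)=T(n/X)^{1/4}$ and $n_0=Xd^2=L^2/y$. Since $g^{-1}\sU g=4R^2d^{3/2}P(v)$, we have
$$
g\,p(v)=u_{\phi'(n_0)}\,g,\qquad \theta(v)=\phi(n_0)-n_0\phi'(n_0).
$$
We integrate over $x\in[0,1]$ using {\bf (K1)} and Parseval's identity, and substitute $t=ny$ in the $n$th term. This gives
$$
I=\int\chi(r)\int_{\R^\times}W_r(t)\overline{W_r^*(t)}\,J(t)\,\frac{dt}{|t|}\,dr,
$$
where, with $n_0=nL^2/t$,
$$
J(t)=\frac1{|t|}\sum_{n:\,nt>0}\langle A_f(n),A_{f^*}(n)\rangle\,w\Big(\frac{n_0}X\Big)\,e\big(\phi(n_0)+(n-n_0)\phi'(n_0)\big).
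$$
By {\bf (MS)}, $J(t)\ll XL^{-2}$ for all $t$, even with absolute values inside the sum. Let $\tau=|tL^{-2}-1|$. If $\tau\le\frac12$, then $n-n_0\ll\tau X$ for $n\asymp X$, and Taylor's formula together with {\bf (MS)} gives
$$
L^2J(t)=S(X,T)+O\big(X(\tau+T\tau^2)\big).
$$
For $\tau>\frac12$ this holds trivially. By Cauchy--Schwarz and parts (b) and (c) of Proposition \ref{prop:vector}, we obtain $L^2I=S(X,T)+O(X(L^{-1}+TL^{-2}))$. This is \eqref{eq:unfold}. Since $I\ll\|\Theta F\|_2$, it remains to estimate this norm.

\medskip

\emph{Step 2. Exchanging two shears.} We have
\begin{equation}\label{eq:square}
\|\Theta F\|_2^2=\int_\XX\sum_{\tilde v,\tilde v'\in Y_g}\psi(\tilde v)\psi(\tilde v')\,e\big(\theta(\tilde v)-\theta(\tilde v')\big)\big\langle F(g\,p(\tilde v)),F(g\,p(\tilde v'))\big\rangle\,dg .
\end{equation}
For $m\in Y$ define $\kappa_m(g)=g\,p(mg)$. This map preserves the vector $mg$. The fibers of $g\mapsto mg$ are cosets of the unipotent stabilizer of $m$, and $\kappa_m$ acts on each fiber by a translation. Hence $\kappa_m$ is a measure preserving bijection of $G$. Moreover $\kappa_{m\gamma^{-1}}(\gamma g)=\gamma\kappa_m(g)$ for $\gamma\in\Gamma$. Therefore
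$$
(m,m',g)\longmapsto(m,m',h),\qquad h=\kappa_{m'}(\kappa_m(g)),
$$
defines a measure preserving bijection of $\mathcal P$.

We make this substitution in \eqref{eq:square}, where $\tilde v=mg$ and $\tilde v'=m'g$. Let $v=mh$ and $v'=m'h$. The element $\kappa_m(g)$ takes $m$ to $\tilde v$ and $m'$ to $v'$, so
\begin{equation}\label{eq:subst}
g\,p(\tilde v)=h\,p(v')^{-1},\qquad \tilde v=v\,p(v')^{-1},\qquad \tilde v'=v'p(\tilde v)^{-1}.
\end{equation}
If $\tilde v,\tilde v'\in B_1$, then $v'$ and $v$ lie within $O(\delta)$ of $B_1$. We may therefore restrict to $v,v'\in B_2$, and regard $\tilde v,\tilde v'$ as functions of $(v,v')$. We then have
$$
g\,p(\tilde v')=h\,p(v)^{-1}\exp Z,\qquad\text{where }\ Z=\log\big(p(v)\,p(v')^{-1}p(\tilde v)^{-1}p(\tilde v')\big).
$$

The quantities $\tilde v,\tilde v',Z$ are smooth functions of $(v,v',\delta)$ near $\delta=0$. From now on $O(\delta^j)$ denotes a function which is $\ll\delta^j$ together with each of its derivatives in the vector variables. Since $\tilde v-v$ and $\tilde v'-v'$ are $O(\delta)$, the Campbell--Hausdorff formula gives
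\begin{equation}\label{eq:Z}
Z=\delta\big(P(v)-P(\tilde v)\big)+\delta\big(P(\tilde v')-P(v')\big)-\delta^2[P(v),P(v')]+O(\delta^3).
\end{equation}
In particular $Z=O(\delta^2)$.

We now use \eqref{eq:scalar} to replace $F(hp(v)^{-1}\exp Z)$ by $e(L^2Z_{12})F(hp(v)^{-1})$. This changes \eqref{eq:square} by
$$
\ll\delta^2\int_0^1\int_\XX\sum_{v,v'\in Y_h\cap B_2}\big|F(hp(v')^{-1})\big|\,F^\sharp\big(hp(v)^{-1}\exp tZ\big)\,dh\,dt .
$$
By Cauchy--Schwarz, Lemma \ref{lem:perturb} and Proposition \ref{prop:vector}(a), this is $\ll\delta^2R^4\|F\|_2\|F^\sharp\|_2\ll\delta^2LR^4=R^{7/2}$. Hence
\begin{equation}\label{eq:swapped}
\|\Theta F\|_2^2=\int_\XX\sum_{v,v'\in Y_h\cap B_2}\Omega(v,v')\big\langle F(hp(v')^{-1}),F(hp(v)^{-1})\big\rangle\,dh+O(R^{7/2}),
\end{equation}
where
$$
\Omega(v,v')=\psi(\tilde v)\psi(\tilde v')\,e\big(\theta(\tilde v)-\theta(\tilde v')-L^2Z_{12}\big).
$$

Let $\Omega_h$ be the matrix $(\Omega(v,v'))$ indexed by $Y_h\cap B_2$. The integrand in \eqref{eq:swapped} is bounded in absolute value by $\|\Omega_h\|\sum_v|F(hp(v)^{-1})|^2$. By Lemma \ref{lem:perturb} and Proposition \ref{prop:vector}(d),
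$$
\int_\XX\Big(\sum_{v}|F(hp(v)^{-1})|^2\Big)^2dh\le\int_\XX\sum_{v,v'}|F(hp(v)^{-1})|^4\,dh\ll R^4\log L,
$$
all sums being over $Y_h\cap B_2$. As $\XX$ has finite volume, H\"older's inequality gives
\begin{equation}\label{eq:reduction}
\|\Theta F\|_2^2\ll X^\vre R^2\Big(\int_\XX\|\Omega_h\|^4\,dh\Big)^{1/4}+R^{7/2}.
\end{equation}

\medskip

\emph{Step 3. The phase of the commutator.} Write $\omega=\omega(v,v')$. From \eqref{eq:shear} and \eqref{eq:subst},
$$
\sqrt{\tilde d}=\sqrt d-\tfrac18\delta\omega+O(\delta^2),\qquad \sqrt{\tilde d'}=\sqrt{d'}+\tfrac18\delta\omega+O(\delta^2).
$$
Also $P(v)_{12}=\frac14\sqrt d$ and $[P(v),P(v')]_{12}=\frac18\omega$. So by \eqref{eq:Z},
$$
Z_{12}=\Big(\frac1{32}+\frac1{32}-\frac18\Big)\delta^2\omega+O(\delta^3)=-\frac{\delta^2\omega}{16}+O(\delta^3).
$$
Recall that $\theta=\frac34T\sqrt d$ and $L^2=T/\delta$. The coefficient of $T\delta\omega$ in the phase of $\Omega$ is therefore $-\frac3{16}+\frac1{16}=-\frac18$. With $\Lambda=T\delta/8$ we obtain
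\begin{equation}\label{eq:phase}
\Omega(v,v')=e\big(\theta(v)-\theta(v')\big)\,\psi(\tilde v)\psi(\tilde v')\,e\big(-\Lambda(\omega(v,v')+O(\delta))\big).
\end{equation}

\medskip

\emph{Step 4. The norm of $\Omega_h$ on average.} We have
$$
\|\Omega_h\|^4\le\operatorname{tr}\big((\Omega_h\Omega_h^*)^2\big)=\sum_{\bv}\Omega(v_1,v_2)\overline{\Omega(v_3,v_2)}\,\Omega(v_3,v_4)\overline{\Omega(v_1,v_4)} .
$$
When we insert \eqref{eq:phase}, the factors involving $\theta$ cancel. Thus
$$
\int_\XX\|\Omega_h\|^4\,dh\le\int\mathcal A\,e(-\Lambda\Phi)\,d\MM,\qquad \Phi=D+O(\delta),
$$
where $\mathcal A$ is supported in the interior of $B_2^4$, and $\mathcal A$ and $\Phi$ have bounded derivatives of every order.

Since $\MM$ is $G$-invariant, we can integrate by parts along $\sH$ and $\sU$. Put $\xi=(\xi_1,\xi_2)=\Lambda^{1/2}(\sH\Phi,\sU\Phi)$. The operator
$$
\mathcal L=\frac1{1+|\xi|^2}\Big(1+\frac i{2\pi}\big(\xi_1\Lambda^{-1/2}\sH+\xi_2\Lambda^{-1/2}\sU\big)\Big)
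$$
fixes $e(-\Lambda\Phi)$. As $\Lambda\gg1$, applying one or more of the vector fields $\Lambda^{-1/2}\sH$ and $\Lambda^{-1/2}\sU$ to $\xi$ or to $\mathcal A$ yields a bounded function. Hence the transpose of $\mathcal L$ satisfies $({}^t\mathcal L)^j\mathcal A\ll_j(1+|\xi|)^{-j}$ for every $j$. Taking $j$ large, we see that the region $|\xi|>X^\vre$ contributes $O(1)$. On the complementary region, \eqref{eq:params} gives
$$
|\sH D|+|\sU D|\ll X^\vre\Lambda^{-1/2}+\delta\ll X^\vre\Lambda^{-1/2}.
$$
By Proposition \ref{prop:quadruples},
\begin{equation}\label{eq:trace}
\int_\XX\|\Omega_h\|^4\,dh\ll X^\vre R^8\big(R^{-2}+\Lambda^{-1/4}\big).
\end{equation}

\medskip

\emph{Step 5. Conclusion.} From \eqref{eq:reduction} and \eqref{eq:trace} we get $\|\Theta F\|_2\ll X^\vre R^2(R^{-1/4}+\Lambda^{-1/32})$. Since $L^2R^2=X$ and $\delta\ll\Lambda^{-1/2}$, formula \eqref{eq:unfold} gives
$$
S(X,T)\ll X^{1+\vre}\big(R^{-1/4}+\Lambda^{-1/32}\big).
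$$
Finally $R^{-1/4}=(T^4/X^3)^{1/28}$ and $\Lambda^{-1/32}\asymp(X/T^6)^{1/224}$, which is \eqref{eq:twist}.
\end{proof}

\begin{remark}
The exponent $\frac14$ in the phase plays a role. For the phase $\alpha\sqrt n$, the computation of Step 3 gives the leading term $-\frac12\alpha^2\det(Rv,Rv')$. This is $G$-invariant, so averaging over $\XX$ gains nothing, and for $\Gamma=\SL_2(\Z)$ it is an integer whenever $\alpha^2\in2\Z$. This reflects the existence, in half-integral weight, of theta series with coefficients supported on squares.
\end{remark}

\begin{remark}
The modular group entered only through {\bf (FE)}. For a general lattice the scattering matrix is not known to be a quotient of zeta functions, and we do not know how to deduce an error term from Theorem \ref{thm:twist}.
\end{remark}

\appendix
\section{The fourth moment of the test vector}

Here we prove the remaining part of Proposition \ref{prop:vector}. The argument uses only the boundedness of $f_0$ and its derivatives.

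\begin{proof}[Proof of Proposition \ref{prop:vector}(d)]
For $\xi\in\R^4$ and $j\ge1$ let $\ell_j(\xi)=\xi_1^j-\xi_2^j+\xi_3^j-\xi_4^j$. Given derivatives $f_1,\dots,f_4$ of $f_0$, of any order including zero, put
$$
\mathcal C(\xi)=\int_\XX\big\langle f_1(gu_{L\xi_1}),f_2(gu_{L\xi_2})\big\rangle\big\langle f_3(gu_{L\xi_3}),f_4(gu_{L\xi_4})\big\rangle\,dg .
$$
Each such correlation is bounded uniformly in $\xi$ and $L$. By \eqref{eq:defF}, taking all $f_j$ equal to $f_0$,
\begin{equation}\label{eq:fourth}
\|F\|_4^4=L^2\int_{\R^4}\prod_{j=1}^4\widehat\varpi(\xi_j)\cdot\mathcal C(\xi)\,e(-L\ell_1(\xi))\,d\xi .
\end{equation}

\medskip
\emph{Step 1. Two directions in which $\mathcal C$ varies slowly.} Write $\sU_j\mathcal C$ for the correlation in which $f_j$ is replaced by $\sU f_j$, and similarly for $\sH$ and $\sV$. Then $\partial_j\mathcal C=L\,\sU_j\mathcal C$. The integral defining $\mathcal C$ is unchanged when $g$ is replaced by $g\exp(t\sH)$ or $g\exp(t\sV)$. Differentiate in $t$, and use
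$$
\Ad(u_{-x})\sH=\sH+x\sU,\qquad \Ad(u_{-x})\sV=\sV-2x\sH-x^2\sU .
$$
For the vector fields $\sD_1=\sum\xi_j\partial_j$ and $\sD_2=\sum\xi_j^2\partial_j$ we obtain
$$
\sD_1\mathcal C=-\sum_j\sH_j\mathcal C,\qquad \sD_2\mathcal C=\sum_j\big(L^{-1}\sV_j-2\xi_j\sH_j\big)\mathcal C .
$$
By induction, every iterated derivative of $\mathcal C$ along $\sD_1,\sD_2$ is bounded by a polynomial in $\xi$, uniformly in $L$.

\medskip
\emph{Step 2. Integration by parts.} We have
$$
\sD_1\ell_1=\ell_1,\qquad \sD_2\ell_1=\ell_2,\qquad \sD_1\ell_2=2\ell_2,\qquad \sD_2\ell_2=2\ell_3 .
$$
Since $x^3+y^3$ is a polynomial in $x+y$ and $x^2+y^2$, the polynomial $\ell_3$ lies in the ideal generated by $\ell_1$ and $\ell_2$. So $\sD_1$ and $\sD_2$ preserve this ideal. The operator
$$
\frac1{1+L^2\ell_1^2+L^2\ell_2^2}\Big(1+\frac i{2\pi}\big(L\ell_1\sD_1+L\ell_2\sD_2\big)\Big)
$$
fixes $e(-L\ell_1)$. Its coefficients, and all their iterated derivatives along $\sD_1,\sD_2$, are therefore bounded by a polynomial in $\xi$ times $(1+L|\ell_1|+L|\ell_2|)^{-1}$. The divergences of $\sD_1,\sD_2$ are polynomials, and $\widehat\varpi$ is a Schwartz function. Integrating by parts four times in \eqref{eq:fourth} gives
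$$
\|F\|_4^4\ll L^2\int_{\R^4}\frac{d\xi}{(1+|\xi|)^{8}(1+L|\ell_1|)^2(1+L|\ell_2|)^2}.
$$

\medskip
\emph{Step 3. The remaining integral.} Use the linear coordinates $\ell_1$, $t=\xi_1-\xi_2$, $\sigma=\xi_1+\xi_2$ and $\sigma'=\xi_3+\xi_4$, in which $\ell_2=t\sigma+(\ell_1-t)\sigma'$. Bound $(1+|\xi|)^{-8}$ by a constant times $\big((1+|t|)(1+|\sigma|)(1+|\sigma'|)\big)^{-2}$. The integral over $\sigma$ is $O(\min(1,(L|t|)^{-1}))$. The integrals over $t$, $\ell_1$ and $\sigma'$ then contribute $O(L^{-1}\log L)$, $O(L^{-1})$ and $O(1)$ respectively. Hence $\|F\|_4^4\ll\log L$.
\end{proof}

\end{document}
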